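\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\rk}{rk}
\newcommand{\FI}{{\mathrm{FI}}}
\newcommand{\VIC}{{\mathrm{VIC}}}
\newcommand{\SI}{{\mathrm{SI}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\hd}{{\mathrm{hd}}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\bS}{{\mathbb{S}}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cC}{{\mathcal{C}}}
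\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\ov}{\overline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[A linear bound for homology]{A linear bound for homology of $\VIC(\Z)$-modules and $\SI(\Z)$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if a $\VIC(\Z)$-module or an $\SI(\Z)$-module over $\Q$ is presented in finite degree, then all its homological degrees are finite and grow at most linearly, at a rate depending only on the degree of the presentation. Consequently these modules form an abelian category, although noetherianity fails. We also prove that the statement is false over every proper subring of $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the homology of modules over the categories $\VIC(\Z)$ and $\SI(\Z)$, which are to $\GL_n(\Z)$ and $\Sp_{2n}(\Z)$ what $\FI$ is to the symmetric groups. We first set up the terminology of \cite{MPW} and \cite{PS} in a form that covers both categories.

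Let $\Lambda$ be either $\Z$ (the \emph{symplectic case}) or $\Z\times\Z$ (the \emph{linear case}). A \emph{lattice} is a $\Lambda$-module $V$ which is free of finite rank $\rk V$ over $\Z$, together with an alternating $\Z$-bilinear form $\langle\ ,\ \rangle:V\times V\to\Z$, possibly degenerate. In the linear case the idempotents of $\Lambda$ give $V=V_+\oplus V_-$, and we require $V_+$ and $V_-$ to be isotropic. A \emph{morphism} is a split injective $\Lambda$-linear map preserving the form. A \emph{sublattice} is a direct summand as a $\Lambda$-module, with the restricted form.

Let $\HH$ be the lattice with basis $u,u'$ and $\langle u,u'\rangle=1$; in the linear case $u\in\HH_+$ and $u'\in\HH_-$. Every unimodular lattice is isomorphic to an orthogonal sum $\HH^n$, and we call $n$ its \emph{genus}. Let $\cU$ be the category of unimodular lattices, and put $G_n=\Aut(\HH^n)$. In the symplectic case $\cU=\SI(\Z)$ and $G_n=\Sp_{2n}(\Z)$. In the linear case $V\mapsto V_+$ identifies $\cU$ with $\VIC(\Z)$, and $G_n=\GL_n(\Z)$.

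A \emph{$\cU$-module} over a commutative ring $\kk$ is a functor $M$ from $\cU$ to $\kk$-modules. Its \emph{degree} is $\deg M=\sup\{n\mid M(\HH^n)\neq0\}$. Let $H_0(M)(V)$ be the quotient of $M(V)$ by the images of all non-invertible morphisms with target $V$. Let $H_p$ be the left derived functors of $H_0$, and put
\[ \hd_p(M):=\deg H_p(M). \]
A module is \emph{free and generated in degree $\le r$} if it is a direct sum of modules $P_a:=\kk[\Hom_\cU(\HH^a,-)]$ with $a\le r$. The cokernel of a map between two such modules is said to be \emph{presented in degree $\le r$}. There may be infinitely many generators and relations.

We can now state the theorem of this paper.

\begin{theorem} \label{main}
For each $r\ge0$ there is a constant $c$ with the following property. If $M$ is a $\VIC(\Z)$-module or an $\SI(\Z)$-module over a $\Q$-algebra, and $M$ is presented in degree $\le r$, then
\[ \hd_p(M)\le c\,(p+1)\quad\text{for every } p\ge0. \]
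\end{theorem}

Section \ref{proof section} is devoted to the proof.

For $\FI$-modules over any ring, Church and Ellenberg \cite[Theorem A]{CE} bounded all homological degrees in terms of a presentation, and Gan \cite{Ga} derived their bound from a long exact sequence for the shift functor. Analogues have been proved for linear groups over finite fields; see \cite{GL}, \cite{GT}, \cite{MW}, \cite{Na}. Over $\Z$, which is the case relevant to Torelli groups, noetherianity fails \cite{PS}. Here Miller, Patzt and Wilson \cite{MPW} proved finiteness of the homological degrees for modules of finite polynomial degree; see also \cite{MPP}. To our knowledge, even the finiteness of $\hd_2(M)$ in Theorem \ref{main} is new. We do not compute $c$, and we do not prove the sharper statement that $\hd_p(M)-p$ is bounded.

The induction in \cite{Ga} compares a module with its shift through a map whose kernel and cokernel are simpler. For $\cU$-modules the cokernel of this map is not simpler. We instead shift by a lattice with zero form, and then localize with respect to the group algebra of a free abelian group of transvections.

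Section \ref{applications} contains three applications. We show that the rational modules presented in finite degree form an abelian category and have bounded torsion degree. We deduce central stability for the rational homology of the Torelli groups of free groups and of surfaces, in every homological degree. Finally, we show that Theorem \ref{main} fails over each proper subring of $\Q$, so that the integral theorem of Church and Ellenberg has no analogue for $\VIC(\Z)$ or $\SI(\Z)$.

\section{The linear bound} \label{proof section}

\subsection{The central stability complex}
In this subsection $\kk$ is arbitrary. The role of the Koszul complex in \cite{Ga} is played by the following complex from \cite{Pa} and \cite{PS}.

A \emph{$p$-frame} in a unimodular lattice $V$ is a morphism $f:\HH^p\to V$. Write $f^\perp$ for the orthogonal complement of its image. For a $\cU$-module $M$, put
\[ K_p(M)(V):=\bigoplus_{f:\HH^p\to V}M(f^\perp). \]
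The differential is the alternating sum of the $p$ maps which delete one copy of $\HH$ from the frame. This is a complex of $\cU$-modules. It is exact in $M$, it commutes with direct sums and filtered colimits, and its zeroth homology is $H_0(M)$. The map $K_\bullet(M)(V)\to K_\bullet(M)(V\oplus\HH)$ has an $\Aut(V)$-equivariant null-homotopy, which places the new copy of $\HH$ at the front of each frame.

Put $h_p(M):=\deg H_p(K_\bullet M)$. We call $M$ \emph{linear} if there is $c$ such that $h_p(M)\le c(p+1)$ for all $p$. If two terms of a short exact sequence are linear, then so is the third.

The next theorem is a weak form of the connectivity results in \cite[Section 2]{MPW}, which build on \cite{Ch} and \cite{MK}.

\begin{theorem} \label{connectivity}
There is an integer $\kappa\ge1$ such that, for any $x_1,\dots,x_s\in\HH^n$, the complex spanned by the frames orthogonal to all the $x_i$ has no homology in degree $p$ when $n>\kappa(s+p+1)$.
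\end{theorem}

We write $\kk[V^s]$ for the functor sending $V$ to the free $\kk$-module on the set $V^s$, and we use similar notation for other functors.

\begin{lemma} \label{basic}
Let $M$ be a $\cU$-module.
\begin{itemize}
\item[(i)] Any $s$ elements of $\HH^n$ lie in a unimodular sublattice of genus $\le2s$.
\item[(ii)] One has $h_p(P_a)\le a+\kappa(p+1)$, $h_p(\kk[V^s])\le\kappa(s+p+1)$, and $h_p(M)\le\deg M+p$.
\item[(iii)] If $F_\bullet\to M$ is any resolution, then $h_p(M)\le\max_{i+q=p}h_q(F_i)$.
\item[(iv)] Let $c\ge\kappa$ and $a\le\infty$. If $h_p(M)\le g+cp$ for all $p\le a$, then $M$ has a free resolution in which $F_p$ is generated in degree $\le g+cp$ for all $p\le a$. In particular $\hd_p(M)\le g+cp$ for these $p$.
\item[(v)] For finite $a$, one has $h_p(M)<\infty$ for all $p\le a$ if and only if $\hd_p(M)<\infty$ for all $p\le a$. For $a=1$ this says that $M$ is presented in finite degree.
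\item[(vi)] The tensor product of two modules presented in degree $\le r$ is presented in a degree bounded in terms of $r$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) A primitive vector (of $V_+$ or $V_-$, in the linear case) lies in a copy of $\HH$. Project the remaining vectors to the orthogonal complement and repeat.

(ii) The first two complexes are direct sums of complexes as in Theorem \ref{connectivity}. The third bound is clear.

(iii) Use the long exact sequences in homology.

(iv) Choose a surjection $F_0\to M$ with $F_0$ free and generated in degree $\le g$. For $p\le a-1$, its kernel $M'$ satisfies
\[ h_p(M')\le\max\{h_{p+1}(M),h_p(F_0)\}\le(g+c)+cp. \]
Now repeat with $M'$.

(v) By the same dimension shifting, either condition is equivalent to the existence of a free resolution with $F_0,\dots,F_a$ generated in finite degree.

(vi) The module $P_a\otimes P_{a'}$ is a direct summand of $\kk[V^{2a+2a'}]$. Apply (ii), (iv) and right exactness.
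\end{proof}

The proof of (iv) uses only three things: the complex is exact in $M$, its zeroth homology detects generators, and free modules satisfy the first bound in (ii). We shall apply the same argument in two other categories.

For the rest of Section \ref{proof section} we take $\kk=\Q$, and we write $V_\Q=V\otimes\Q$.

\subsection{Symmetric powers}
It is essential that the next lemma is uniform in $N$ and $m$.

\begin{lemma} \label{resolutions}
On the category of free abelian groups of finite rank and split injections, each of the functors $\Q[V/NV]$ $(N\ge1)$ and $\Sym^m(V_\Q)$ $(m\ge0)$ has a resolution whose $i$-th term is a direct sum of direct summands of $\Q[V^{i+1}]$.
\end{lemma}
\begin{proof}
For $\Q[V/NV]$, take the \v{C}ech nerve of the surjection $V\to V/NV$. Its set of $i$-simplices is naturally in bijection with $V^{i+1}$.

Let $M$ be a functor and $\mathcal P$ a set of hyperplanes, that is, corank one summands, of $V$. For $I\subset\mathcal P$, let $V_I$ be the intersection of the members of $I$. Let $C(\mathcal P;M,V)$ be the \v{C}ech complex with terms $\bigoplus_{|I|=i}M(V_I)$. When $\mathcal P$ consists of all hyperplanes, write $\check H_i(M)(V)$ for its homology. Thus $\check H_0(M)$ is the quotient of $M$ by the images of non-invertible morphisms.

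The functor represented by $\Z^d$ is a direct summand of $\Q[V^d]$. When $\rk V>d$, its complex is a direct sum of augmented chain complexes of nonempty simplices, so it is exact. By dimension shifting, it therefore suffices to prove that
\begin{equation} \label{cech}
\check H_i(\Sym^m)(V)=0\quad\text{for } i<\rk V-1.
\end{equation}
We may assume $m\ge1$. A cycle involves a finite set $\mathcal P$ of hyperplanes. Choose a further set $\mathcal G$ of $s>m$ hyperplanes, in general position on each $W=V_I$ with $I\subset\mathcal P$. For $W\ne0$, the dual of $C(\mathcal G;\Sym^m,W)$ is the complex of global sections of the resolution
\[ \cO(m)\to\bigoplus_{h\in\mathcal G}\cO_h(m)\to\bigoplus_{\{h,h'\}\subset\mathcal G}\cO_{h\cap h'}(m)\to\cdots \]
of $\cO(m-s)$ on $\mathbb P(W_\Q)$. These sheaves have no higher cohomology, and $m-s<0$. Hence $C(\mathcal G;\Sym^m,W)$ has no homology in degrees $<\rk W-1$. For $W=0$ the complex is zero.

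The complex $C(\mathcal P\cup\mathcal G;\Sym^m,V)$ has a filtration whose quotients are the complexes $C(\mathcal G;\Sym^m,V_I)$ shifted by $|I|$. Since $\rk V_I\ge\rk V-|I|$, we obtain \eqref{cech}.
\end{proof}

Let $\bG_n$ be the algebraic group $\Sp_{2n}$ or $\SL_n$, according to the case. For $w\ge0$, let $\Sym_w$ be the $\cU$-module $V\mapsto\Sym(V_\Q^{\oplus w})$. Its graded dual is the ring of polynomial functions of $x_1,\dots,x_w\in V_\Q$. Let $\Har_w\subset\Sym_w$ be the annihilator of the ideal generated by the quadrics $\langle x_i,x_j\rangle$ with $i<j$, or in the linear case by all $\langle x_i^+,x_j^-\rangle$. Let $t$ be the number of these quadrics.

In genus $\ge t$ the quadrics form a regular sequence. Indeed, after assigning a different copy of $\HH$ to each of them, one can choose a monomial order in which their leading monomials are pairwise coprime. So the dual Koszul complex
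\begin{equation} \label{koszul}
0\to\Har_w\to\Sym_w\to\Sym_w\otimes\Q^t\to\cdots\to\Sym_w\otimes{\textstyle\bigwedge^t}\Q^t\to0
\end{equation}
is exact in genus $\ge t$.

We also need the classical description of harmonic tensors and the branching rules; see \cite{GW}. The $\cU$-module $\Har_w$ is a direct sum of copies of modules $\bS_\lambda$. Here $\lambda$ runs over the partitions with at most $w$ parts, or over pairs of such partitions in the linear case. For $n\ge2w+2$ the following hold.
\begin{itemize}
\item[(H1)] The $\bS_\lambda(\HH^n)$ are distinct absolutely irreducible representations of $\bG_n$. If $2r\le w$, they include all irreducible algebraic representations having a nonzero vector fixed by $\bG_{n-r}$.
\item[(H2)] The form induces a perfect pairing of $\bS_\lambda(\HH^n)$ with some $\bS_{\lambda^*}(\HH^n)$, and morphisms preserve this pairing.
\item[(H3)] The space $\Hom_{\bG_n}(\bS_\lambda(\HH^n),\bS_\mu(\HH^{n+1}))$ is zero unless $|\mu|>|\lambda|$ or $\mu=\lambda$. For $\mu=\lambda$ it is spanned by the map induced by $\HH^n\subset\HH^{n+1}$.
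\end{itemize}

\subsection{Modules of finite level}
Fix $N\ge3$. Let $\Gamma_N(V)$ be the kernel of $\Aut(V)\to\GL(V/NV)$. For a $\cU$-module $M$, the coinvariants $\ov M(V):=M(V)_{\Gamma_N(V)}$ form a quotient module. We say that $M$ has \emph{level $N$} if $M=\ov M$. No bound in this subsection depends on $N$.

Let $X_a(V)$ be the set of $\Lambda$-linear maps $\HH^a\to V/NV$ preserving the form modulo $N$. Then $\Q[X_a]$ is a direct summand of $\Q[(V/NV)^{2a}]$. For $n>a$, the group $\bG_n(\Z/N)$ acts transitively on $X_a(\HH^n)$ with stabilizer $\bG_{n-a}(\Z/N)$. Since the maps $\bG_i(\Z)\to\bG_i(\Z/N)$ are onto, the natural map
\begin{equation} \label{Xa}
\ov{P_a}\longrightarrow\Q[X_a]
\end{equation}
is injective, and is bijective except possibly in genus $a$.

The following lemma uses the method of stable coinvariants of \cite{CEF}, which was applied to finite linear groups in \cite{MW}.

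\begin{lemma} \label{level homology}
Let $M_1,M_2,M_3$ be presented in degree $\le D$. The homology $Y$ of any complex $\ov{M_1}\to\ov{M_2}\to\ov{M_3}$ satisfies $\hd_0(Y)\le5D+8$.
\end{lemma}
\begin{proof}
We first claim that, for $n\ge2s+8$, the $G_n$-orbits on $(\HH^n/N)^s$ map bijectively to the $G_{n+1}$-orbits on $(\HH^{n+1}/N)^s$. Surjectivity follows from Lemma \ref{basic}(i).

For injectivity, suppose that $y=gx$ with $x,y\in(\HH^n/N)^s$ and $g\in G_{n+1}$. Let $f:\HH\to\HH^{n+1}$ be the last summand, and put $f'=g^{-1}f$. Both are orthogonal to $x$ modulo $N$. By Lemma \ref{basic}(i), there is a $1$-frame $f''$ orthogonal to $f$, to $f'$, and to a lift of $x$. Let $\sigma$ exchange $f$ with $f''$, and let $\sigma'$ exchange $f''$ with $f'$, each acting trivially on the complement of the two frames. Both fix $x$. Hence $g\sigma'\sigma$ sends $x$ to $y$. It fixes $f$, so it lies in $G_n$. This proves the claim.

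The functor $\Psi_n(M)=M(\HH^D\oplus\HH^n)_{G_n}$ is exact on modules of level $N$. Let $n\ge4D+8$. By the claim and \eqref{Xa}, the map $\Psi_n\to\Psi_{n+1}$ is an isomorphism on $\ov{P_a}$ for $a\le D$. By exactness it is an isomorphism on each $\ov{M_i}$, and hence on $Y$.

It follows that $H_0(Y)(\HH^{D+n+1})$ has no $G_{n+1}$-coinvariants. This is a representation of a finite quotient of $G_{D+n+1}$. Each of its irreducible constituents occurs in some $\ov{P_a}(\HH^{D+n+1})$ with $a\le D$, and so has a nonzero $G_{n+1}$-fixed vector. Therefore the representation is zero.
\end{proof}

\begin{proposition} \label{level linear}
For all $r,w$ there is $c$ such that $h_p(\ov M\otimes\Har_w)\le c(p+1)$ for all $p$, all $N\ge3$, and all $M$ presented in degree $\le r$.
\end{proposition}
\begin{proof}
Put $\ov K_\bullet(M)=\ov{K_\bullet(M)}$, and let $\ov h_p(M)$ be the degree of its $p$-th homology. Write $\ov G_n=G_n/\Gamma_N(\HH^n)$. Then $\ov K_p(M)(\HH^n)$ is induced from the $\ov G_{n-p}$-module $\ov M(\HH^{n-p})$. So $\ov K_\bullet(M)$ depends only on $\ov M$, and $\ov K_\bullet$ is exact on modules of level $N$.

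Since $K_p(P_a)=P_{a+p}$, the module $K_p(M)$ is presented in degree $\le r+p$. By the equivariant null-homotopy, non-invertible morphisms act as zero on the homology of $\ov K_\bullet(M)$. Lemma \ref{level homology} therefore gives
\[ \ov h_p(M)\le5(r+p+1)+8. \]
The complex $\ov K_\bullet(P_a)(\HH^n)$ is induced from $\ov K_\bullet(P_0)(\HH^{n-a})$, so $\ov h_p(P_a)\le a+13(p+1)$. The proof of Lemma \ref{basic}(iv) now gives a resolution of $\ov M$ whose $i$-th term is a direct sum of modules $\ov{P_a}$ with $a\le5r+13(i+1)$.

Taking tensor products of the resolutions in Lemma \ref{resolutions}, we resolve $\Q[(V/NV)^{2a}]\otimes\Sym_w$ with $i$-th term a direct sum of summands of $\Q[V^{2a+w+i}]$. By \eqref{Xa} and Lemma \ref{basic}(ii),(iii),
\[ h_q(\ov{P_a}\otimes\Sym_w)\le\kappa(2a+w+q+1). \]
Lemma \ref{basic}(iii) gives a linear bound for $\ov M\otimes\Sym_w$ depending only on $r$ and $w$. Finally, tensor \eqref{koszul} with $\ov M$. The resulting complex has finite length and its homology has degree $<t$, so the proposition follows.
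\end{proof}

Taking $M=P_0$, we see that $\Har_w$ is linear.

\subsection{Locally finite modules}
A group, or a single operator, acts \emph{locally finitely} on a vector space if every orbit spans a finite-dimensional subspace. Let $x,y\in V$ be orthogonal, with $x\in V_+$ and $y\in V_-$ in the linear case. Define $t_{x,y}\in\Aut(V)$ by
\[ t_{x,y}(v)=v+\langle v,x\rangle y+\langle v,y\rangle x. \]
The use of bounded generation in the next lemma follows Gaifullin \cite{Gai}.

\begin{lemma} \label{bounded generation}
Let $n\ge3$. If every $t_{x,y}$ acts locally finitely on a representation of $G_n$, then so does $G_n$.
\end{lemma}
\begin{proof}
By \cite{CK} and \cite{Ta}, one has $\bG_n(\Z)=\langle g_1\rangle\cdots\langle g_m\rangle$ for finitely many elementary root elements $g_i$. Each $g_i^2$ has the form $t_{x,y}$, and $\bG_n(\Z)$ has finite index in $G_n$.
\end{proof}

By Bass, Milnor and Serre \cite[Theorems 14.1 and 16.2]{BMS}, a finite-dimensional representation of $G_n$ over $\Q$, with $n\ge3$, agrees on some $\Gamma_N(\HH^n)$ with an algebraic representation of $\bG_n$. Harman \cite{Ha} used this to study $\VIC(\Z)$-modules with finite-dimensional values.

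\begin{proposition} \label{locally finite}
Let $M$ be presented in finite degree, and suppose that $G_n$ acts locally finitely on $M(\HH^n)$ for all large $n$. Then $M$ is linear.
\end{proposition}
\begin{proof}
Let $M$ be presented in degree $\le r$, and put $w=2r$. Choose $n_0\ge4r+4$ such that $M(\HH^{n_0})$ is locally finite.

For a finite subset $\alpha$ of the generators, let $M^\alpha$ be the module generated by $\alpha$, subject to all relations which hold among these generators in genus $\le n_0$. Then $M$ is the filtered colimit of the $M^\alpha$, and $M^\alpha(\HH^{n_0})$ embeds in $M(\HH^{n_0})$. For $n\ge n_0$, any two vectors $x,y\in\HH^n$ and any unimodular sublattice of genus $\le r$ lie in a common unimodular sublattice of genus $n_0$. So $t_{x,y}$ acts locally finitely on $M^\alpha(\HH^n)$. By Lemma \ref{bounded generation}, this space is finite-dimensional.

We may therefore assume that $M$ is generated in degree $\le r$, presented in degree $\le n_0$, and finite-dimensional in each genus $\ge n_0$, provided that we find a linear bound depending only on $r$ and $n_0$.

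Fix $n\ge n_0+p+1$. Choose $N$ so that $\Gamma_N(\HH^i)$ acts algebraically on $M(\HH^i)$ for $n_0\le i\le n$. The space $M(\HH^i)$ is spanned by vectors fixed by conjugates of $G_{i-r}$. By Zariski density and (H1), there is a $G_i$-equivariant decomposition
\[ M(\HH^i)=\bigoplus_\lambda Y_{\lambda,i}\otimes\bS_\lambda(\HH^i), \]
where $\Gamma_N(\HH^i)$ acts trivially on $Y_{\lambda,i}$. By (H3), the sums over $|\lambda|\ge m$ give a finite filtration of the restriction of $M$ to genera $n_0,\dots,n$. On the associated graded module, the map from genus $i$ to genus $i+1$ preserves $\lambda$. It is the tensor product of a map $y_{\lambda,i}:Y_{\lambda,i}\to Y_{\lambda,i+1}$ with the structure map of $\bS_\lambda$.

Put $M_\lambda=\ov{M\otimes\bS_{\lambda^*}}$. By (H2), contraction identifies $M_\lambda(\HH^i)$ with $Y_{\lambda,i}$, and it identifies the structure map of $M_\lambda$ with $y_{\lambda,i}$. So in genera $n_0,\dots,n$ the associated graded module is $\bigoplus_\lambda M_\lambda\otimes\bS_\lambda$.

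By Lemma \ref{basic}(vi), the modules $M\otimes\bS_{\lambda^*}$ are presented in a degree bounded in terms of $r$ and $n_0$. Proposition \ref{level linear} gives $c$, depending only on $r$ and $n_0$, such that $h_p(M_\lambda\otimes\bS_\lambda)\le c(p+1)$. The group $H_p(K_\bullet M)(\HH^n)$ involves only genera $n-p-1,\dots,n$. Hence it vanishes if $n>c(p+1)$.
\end{proof}

\subsection{Degenerate lattices}
We now allow degenerate forms, as in \cite{DV}, and a distinguished sublattice, as in the grassmannian functor categories of \cite{Dj}.

For $j\ge0$, let $\cC_j$ be the category of pairs $(W\subset V)$, where $V$ is any lattice and $W$ is a sublattice of rank $j$. Morphisms are morphisms of lattices carrying the first distinguished sublattice onto the second. Thus $\cC:=\cC_0$ is the category of all lattices. A $\cC_j$-module is \emph{free} if it is a direct sum of linearized representable functors. It is \emph{free of bounded rank} if the representing lattices $V$ have bounded rank.

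An object is \emph{$\delta$-bounded} if it is isomorphic to $(W\subset A\oplus\HH^g)$ for some $g$, with $W\subset A$ and $\rk A\le\delta$. For a $\cC_j$-module $E$, define a $\cU$-module $R_\delta E$ by
\[ (R_\delta E)(V):=\bigoplus_{(W\subset A),\ \rk A\le\delta}E(W\subset A\oplus V), \]
where the sum is over isomorphism classes. We call $E$ \emph{linear} if every $R_\delta E$ is linear. For $a\in\{0,1\}$, we say that $E$ has \emph{type $a$} if $h_p(R_\delta E)<\infty$ for all $\delta$ and all $p\le a$.

There is an exact functor $\Delta$ from $\cC_j$-modules to $\cC$-modules, given by
\[ (\Delta E)(V):=\bigoplus_{W\subset V,\ \rk W=j}E(W\subset V). \]
It sends the module represented by $(W\subset V)$ to the module represented by $V$.

\begin{lemma} \label{relative}
\begin{itemize}
\item[(i)] If $P$ is represented by $(W\subset A\oplus\HH^g)$, with $W\subset A$ and $\rk A\le\delta$, then $h_p(R_\delta P)\le g+\kappa(5\delta+p+1)$. In particular, free modules of bounded rank are linear.
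\item[(ii)] A module $E$ has type $a$ if and only if, for each $\delta$, there is a complex $F_a\to\cdots\to F_0\to E\to0$ which is exact on $\delta$-bounded objects, with all $F_i$ free of bounded rank.
\item[(iii)] If $E$ is linear, then $\Delta E$ is linear.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The complex $K_\bullet(R_\delta P)(V)$ is a direct sum indexed by morphisms $(f_0,f_1):A\oplus\HH^g\to A_0\oplus V$ with $\rk A_0\le\delta$. The corresponding summand is spanned by the frames orthogonal to the image of $f_1$.

On $\HH^g$, the map $f_0$ is given by pairing with at most $\delta$ vectors. So it vanishes on a unimodular sublattice of genus $\ge g-2\delta$, on which $f_1$ preserves the form. Hence the image of $f_1$ is spanned by a unimodular sublattice of genus $\le g$ and at most $5\delta$ further vectors. Apply Theorem \ref{connectivity} in the complement of that sublattice. For the last assertion, note that $R_\delta P$ is a summand of $R_{\delta'}P$ when $\delta\le\delta'$.

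(ii) The condition is sufficient by (i). Conversely, if $h_0(R_\delta E)\le g$, then the values of $E$ on $\delta$-bounded objects are generated by its values on the objects $(W\subset A\oplus\HH^i)$ with $W\subset A$, $\rk A\le\delta$ and $i\le g$. This gives $F_0$. If $E$ has type $1$, apply the same argument to the kernel of $F_0\to E$.

(iii) Fix $\delta$ and put $\delta'=\delta+4j$. By (i) and the proof of Lemma \ref{basic}(iv), there are $c$ and a complex $F_\bullet\to E\to0$, exact on $\delta'$-bounded objects, in which $F_p$ is free on objects $(W\subset A\oplus\HH^g)$ with $\rk A\le\delta'$ and $g\le c(p+1)$.

If $V$ is $\delta$-bounded, then every $(W\subset V)$ in $\cC_j$ is $\delta'$-bounded, by Lemma \ref{basic}(i). So $R_\delta\Delta F_\bullet$ resolves $R_\delta\Delta E$. Apply (i) and Lemma \ref{basic}(iii).
\end{proof}

From now on, $B$ and $B'$ denote free $\Lambda$-modules with the zero form, and $\Hom$ means $\Hom_\Lambda$. The abelian group $\Hom(V,B)$ acts on the lattice $V\oplus B$ by
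\[ [\tau](v,y)=(v,\,y+\tau v). \]
If $e$ is an element of a module at $V$, we write $e_B$ for its image at $V\oplus B$.

We call a $\cC_j$-module $E$ \emph{quasi-unipotent} if there is $B=\Lambda^b$ with the following property: for all $e\in E(W\subset V)$ and $\tau\in\Hom(V/W,B)$, one has $([\tau]^N-1)^me_B=0$ for some $N,m\ge1$. This property passes to submodules and quotients.

\begin{proposition} \label{quasi-unipotent}
A quasi-unipotent $\cC_j$-module $E$ of type $1$ is linear. So is each of its submodules of type $0$.
\end{proposition}
\begin{proof}
We start with an observation. Let $X,Y$ be invertible operators whose commutator $Z$ commutes with both. Suppose that the $X$-orbit and the $Y$-orbit of a vector $e$ each span a finite-dimensional space. Then so does its $Z$-orbit. Indeed, since $X^aY^{a'}=Z^{aa'}Y^{a'}X^a$, the $\langle X,Y\rangle$-module generated by $e$ is finitely generated over $\Q[Z^{\pm1}]$. If its rank $\rho$ were positive, determinants would give $Z^\rho=1$ in the field $\Q(Z)$. So it is a torsion module, and hence finite-dimensional.

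Let $M=R_\delta E$ be presented in degree $\le r$, and let $V$ be unimodular of genus $\ge r+4+2b$, where we may assume $b\ge1$. We claim that each $t_{x,y}$ acts locally finitely on $M(V)$. It suffices to consider a vector $e$ coming from genus $\le r$. Then $e$ comes from a unimodular $V_1\subset V$ of genus $\le r+4$ which contains $x$ and $y$.

Let $u,u'$ be the basis of a copy of $\HH$ in $V_1^\perp$. Since $V_1^\perp$ has genus $\ge2b$, there is a morphism $B\to V_1^\perp$ whose image contains $u'$. For $v\in V_1$ one has $t_{x,u'}^{\,i}(v)=v+i\langle v,x\rangle u'$. Thus $t_{x,u'}^{\,i}e$ is the image of $[\tau]^ie_B$, where $\tau=\langle-,x\rangle u'$ on $V_1$ and $\tau=0$ on the summand $A$ in the definition of $R_\delta$. So the $t_{x,u'}$-orbit of $e$ spans a finite-dimensional space. The same holds for $t_{u,y}$.

A direct computation shows that the commutator of $t_{x,u'}$ and $t_{u,y}$ is $t_{x,y}$, and that it commutes with both. The claim follows from the observation. By Lemma \ref{bounded generation} and Proposition \ref{locally finite}, $M$ is linear.

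If $E'\subset E$ has type $0$, then $E/E'$ is quasi-unipotent of type $1$. So $E/E'$ is linear, and hence $E'$ is linear.
\end{proof}

\subsection{A localized shift functor}
For linear groups over finite fields, Nagpal \cite{Na} modifies the shift functor by taking coinvariants of a unipotent group. Over $\Z$ this operation is not exact, and we use localization in its place.

Let $B=\Lambda^b$ with $b\ge2$. The group algebra $\Q[\Hom(V,B)]$ is commutative and noetherian. For a sublattice $W\subset V$, let $S_W$ be the multiplicative set generated by the elements $[\tau]-1$ with $\tau|_W\ne0$. For a $\cC$-module $M$, put
\[ (L_BM)(W\subset V):=S_W^{-1}M(V\oplus B). \]
For $V\subset V'$, the restriction map $\Hom(V',B)\to\Hom(V,B)$ is onto, and it carries $S_W$ onto $S_W$. So for each $j$ we obtain an exact functor $L_B$ from $\cC$-modules to $\cC_j$-modules.

\begin{lemma} \label{type of shift}
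If $M$ has type $1$, then $L_BM$ has type $1$.
\end{lemma}
\begin{proof}
Let $P$ be represented by $A$. Then $P(V\oplus B)=\bigoplus_{A'\subset V}Q(A')$, where $Q(A')$ is spanned by the morphisms $A\to A'\oplus B$ whose first component has finite cokernel. Only sublattices with $\rk A'\le\rk A$ contribute, and $\Hom(V,B)$ acts on $Q(A')$ through $\Hom(A',B)$. If $W\not\subset A'$, some $\tau$ vanishes on $A'$ but not on $W$, so $S_W^{-1}Q(A')=0$. Hence
\[ (L_BP)(W\subset V)=\bigoplus_{W\subset A'\subset V}S_W^{-1}Q(A'). \]
This module is induced from representations of the groups $\Aut(W\subset A')$. Free presentations of these representations give a presentation of $L_BP$ by free modules on objects of rank $\le\rk A$.

If $(W\subset V)$ is $\delta$-bounded, then $V\oplus B$ is $(\delta+\rk B)$-bounded. The lemma now follows from Lemma \ref{relative}(ii) and the exactness of $L_B$.
\end{proof}

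Let $\chi$ be a character of $\Hom(V,B)$ with values in the multiplicative group of a field $F$ of characteristic zero. Define a $\Q$-linear map
\begin{gather*}
\ell_\chi:\Hom(V,\Lambda)\otimes\Q\longrightarrow\Hom_\Z(B,F^\times\otimes\Q),\\
\ell_\chi(\varphi)(y)=\chi(\varphi(-)y)\otimes1 \qquad (\varphi\in\Hom(V,\Lambda),\ y\in B).
\end{gather*}
Its kernel is $\Lambda$-stable, so it is the annihilator of a sublattice $W(\chi)\subset V$, and $\rk W(\chi)=\rk\ell_\chi$. Equivalently, $W(\chi)$ is the smallest $W$ such that $\chi$ maps $\Hom(V/W,B)$ to roots of unity.

A prime ideal $\mathfrak p$ of $\Q[\Hom(V,B)]$ defines a character with values in its residue field, and hence a sublattice $W(\mathfrak p)$. If $\mathfrak p\subset\mathfrak q$, then $W(\mathfrak q)\subset W(\mathfrak p)$.

\begin{lemma} \label{support}
Let $v\in M(V)$, and let $J\subset\Q[\Hom(V,B)]$ be the annihilator of $v_B$. Then $v_B$ is nonzero in $(L_BM)(W\subset V)$ if and only if $W\subset W(\mathfrak p)$ for some minimal prime $\mathfrak p$ of $J$.
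\end{lemma}
\begin{proof}
Suppose $J\cap S_W=\emptyset$. Then some minimal prime $\mathfrak p$ of $J$ is disjoint from $S_W$. If $W\not\subset W(\mathfrak p)$, choose $\tau$ vanishing on $W(\mathfrak p)$ but not on $W$. Then $[N\tau]-1\in\mathfrak p\cap S_W$ for some $N\ge1$, a contradiction.

Conversely, suppose that $W\subset W(\mathfrak p)$ and that $\prod_i([\tau_i]-1)\in J$, where $\tau_i|_W\ne0$. Let $\chi$ be the character of $\mathfrak p$. The group $\SL_b(\Lambda)\subset\Aut(B)$ fixes $v_B$, so it preserves $J$. Hence for each $g\in\SL_b(\Lambda)$ there is $i$ with $\chi(g\tau_i)=1$.

The map $g\mapsto\chi(g\tau_i)\otimes1$ extends to a $\Q$-linear map on the matrix algebra $\mathrm M_b(\Lambda\otimes\Q)$. The Zariski closure of $\SL_b(\Lambda)$ is irreducible, so one of these linear maps vanishes on all of $\SL_b(\Lambda)$. Since $b\ge2$, it vanishes on the whole matrix algebra. So all coordinates of this $\tau_i$ lie in $\ker\ell_\chi$. Thus $\tau_i$ vanishes on $W(\mathfrak p)$, a contradiction.
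\end{proof}

Let $j\ge-1$. We say that $M$ has \emph{support rank $\le j$} if there is $B=\Lambda^b$, with $b\ge2$, such that the map
\[ M(V)\to(L_BM)(W\subset V),\qquad v\mapsto v_B, \]
is zero whenever $\rk W>j$. If $\Lambda^b$ has this property, then so does $\Lambda^{b+1}$. By Lemma \ref{support}, the property says that $\rk W(\mathfrak p)\le j$ for every prime $\mathfrak p$ containing the annihilator of some $v_B$.

\begin{lemma} \label{shift is quasi-unipotent}
If $M$ has support rank $\le j$ with respect to $B$, where $j\ge0$, then the $\cC_j$-module $L_BM$ is quasi-unipotent.
\end{lemma}
\begin{proof}
Put $B'=\Lambda^{b+1}$. Let $(W\subset V)$ be in $\cC_j$, and let $v\in M(V\oplus B)$. Let $J$ be the annihilator of $v_{B'}\in M(V\oplus B\oplus B')$ in $\Q[\Hom(V,B\oplus B')]$, and put $J'=J\cap\Q[\Hom(V,B')]$.

We first note that
\begin{equation} \label{rank bound}
\rk W(\mathfrak q)\le j\quad\text{for every prime }\mathfrak q\supset J'.
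\end{equation}
Indeed, $\mathfrak q$ contains the contraction of a minimal prime $\tilde{\mathfrak p}$ of the annihilator of $v_{B'}$ in $\Q[\Hom(V\oplus B,B')]$. One has $\rk W(\tilde{\mathfrak p})\le j$ by hypothesis, and contraction replaces the map $\ell$ by its restriction to a subspace.

Now let $\mathfrak p\supset J$ be a prime disjoint from $S_W\subset\Q[\Hom(V,B)]$. Write its character as $(\chi,\chi')$, according to the decomposition $B\oplus B'$. As in Lemma \ref{support}, we have $W\subset W(\chi)$. We claim that $W(\chi')\subset W$.

Choose a basis vector $y$ of $B'$, and write $B'=\Lambda y\oplus B$. Accordingly write $\ell_{\chi'}=(\ell_1,\ell_2)$, and let $\pi:B'\to B$ be the projection. For $m\in\Z$, the automorphism
\[ (z,z_1,z_2)\mapsto(z,\,z_1+m\pi z_2,\,z_2) \]
of $V\oplus B\oplus B'$ fixes $v_{B'}$. It conjugates $(\sigma,\sigma')\in\Hom(V,B\oplus B')$ to $(\sigma+m\pi\sigma',\sigma')$. So this substitution preserves $J$, and the character $\sigma'\mapsto\chi(m\pi\sigma')\chi'(\sigma')$ kills $J'$. By \eqref{rank bound},
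\[ \rk(\ell_1,\ \ell_2+m\ell_\chi)\le j\quad\text{for all }m. \]
Dividing the second component by $m$ and letting $m\to\infty$, we obtain $\rk(\ell_1,\ell_\chi)\le j$.

The kernel of $\ell_\chi$ is contained in the annihilator of $W$, which has codimension $j$. So the kernel of $(\ell_1,\ell_\chi)$ equals this annihilator. In particular $\ell_1$ vanishes on it. Since $y$ was an arbitrary basis vector, the claim follows.

Let $\tau\in\Hom(V/W,B')$. By the claim, every prime of the noetherian ring $S_W^{-1}(\Q[\Hom(V,B\oplus B')]/J)$ contains $[\tau]^N-1$ for some $N$. One value of $N$ works for all minimal primes, and then $[\tau]^N-1$ is nilpotent. So a power of it kills the image of $v$ in $(L_BM)(W\subset V\oplus B')$. As $[\tau]$ commutes with $S_W$, the same holds for $s^{-1}v$ with $s\in S_W$.
\end{proof}

\begin{proposition} \label{reduction}
Let $M$ be a $\cC$-module of type $1$ with support rank $\le j$, where $j\ge0$. Then there is a homomorphism from $M$ to a linear $\cC$-module whose kernel and cokernel have support rank $\le j-1$.
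\end{proposition}
\begin{proof}
Choose $B$ as in the definition of support rank. Let $E\subset L_BM$ be the $\cC_j$-submodule whose value at $(W\subset V)$ is the image of $M(V)$.

If $P$ is represented by $A$, the $\cC_j$-module $(W\subset V)\mapsto P(V)$ is generated by its values on objects of rank $\le j+\rk A$. By Lemma \ref{relative}(ii), it follows that $E$ has type $0$. By Lemmas \ref{type of shift} and \ref{shift is quasi-unipotent} and Proposition \ref{quasi-unipotent}, $E$ is quasi-unipotent and linear. By Lemma \ref{relative}(iii), $\Delta E$ is linear.

Define $\theta:M\to\Delta E$ by sending $v\in M(V)$ to the family of its images in the spaces $E(W\subset V)$. By Lemma \ref{support}, the image at $W$ is nonzero only when $W=W(\mathfrak p)$ for one of finitely many primes $\mathfrak p$. So $\theta(v)$ lies in the direct sum.

Suppose $V\subset V'$, and let $W\subset V'$ be a sublattice not contained in $V$. Some $\tau$ vanishes on $V$ but not on $W$, and $[\tau]-1$ kills $v_B$. So $v$ has zero image in $E(W\subset V')$. This shows that $\theta$ is a homomorphism. Its kernel has support rank $\le j-1$ by construction.

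Let $B'$ exhibit $E$ as quasi-unipotent. The cokernel of $\theta$ is spanned by the classes $\bar e$ of elements $e\in E(W\subset V)$. Let $W'\subset V$ have rank $\ge j$. We must show that an element of $S_{W'}\subset\Q[\Hom(V,B')]$ kills $\bar e_{B'}$.

If $W'\ne W$, choose $\tau\in\Hom(V/W,B')$ with $\tau|_{W'}\ne0$. Then some $([N\tau]-1)^m$ kills $e_{B'}$.

If $W'=W$, choose $v\in M(V)$ with image $e$. Then
\[ \theta(v)=e+e_1+\cdots+e_s,\qquad e_i\in E(W_i\subset V),\quad W_i\ne W. \]
By the previous case, each $(e_i)_{B'}$ is killed by an element of $S_W$. The product of these elements kills $\bar e_{B'}=-\sum_i(\bar e_i)_{B'}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We first prove, by induction on $j$, that a $\cC$-module $M$ of type $1$ and support rank $\le j$ is linear.

If $j=-1$, then taking $W=0$ shows that $v_B=0$ for all $v$. So $M$ is quasi-unipotent, and Proposition \ref{quasi-unipotent} applies.

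If $j\ge0$, let $\theta$ be given by Proposition \ref{reduction}. Its cokernel has type $1$, and so is linear by induction. Hence its image is linear. The long exact sequence in homology then shows that its kernel has type $1$. So the kernel is linear by induction, and therefore $M$ is linear.

Now let $M$ be a $\cU$-module over $\Q$ presented in degree $\le r$. Since $\cU$ is a full subcategory of $\cC$, the same presentation defines a $\cC$-module $\widetilde M$ of type $1$ with $R_0\widetilde M=M$. The space $\widetilde M(V)$ is spanned by elements $v$ coming from sublattices $A\subset V$ of rank $\le2r$. If $\rk W>2r$, some $\tau$ vanishes on $A$ but not on $W$, and $[\tau]-1$ kills $v_B$. So $\widetilde M$ has support rank $\le2r$. Hence $M$ is linear.

One constant $c$ works for all $M$ presented in degree $\le r$. Otherwise, a direct sum of such modules would be presented in degree $\le r$ without being linear.

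Finally, a module over a $\Q$-algebra which is presented in degree $\le r$ remains so over $\Q$, and the numbers $h_p$ do not depend on the ring of scalars. The theorem follows from Lemma \ref{basic}(iv). \qed

\section{Applications} \label{applications}

\subsection{Kernels and torsion}
For $\FI$-modules, both parts of the next corollary go back to \cite{CE}; the bound on torsion is also proved in \cite{Ga}.

\begin{corollary} \label{abelian}
Let $\kk$ be a $\Q$-algebra.
\begin{itemize}
\item[(i)] The $\cU$-modules presented in finite degree are closed under kernels, images, cokernels and extensions.
\item[(ii)] For each $r$ there is $n_0$ such that $M(\HH^n)\to M(\HH^{n+1})$ is injective for all $n\ge n_0$ and all $M$ presented in degree $\le r$.
\end{itemize}
\end{corollary}
\begin{proof}
(i) Closure under cokernels and extensions follows from Lemma \ref{basic}(v). By Theorem \ref{main}, the source, target and cokernel of a homomorphism have all homological degrees finite. By the long exact sequences, so do its image and kernel.

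(ii) Put $(\Sigma M)(V)=M(V\oplus\HH)$. The module $\Sigma P_a$ is a direct sum of summands of $\kk[V^{2a}]$, so $\Sigma M$ is presented in finite degree. By (i), the kernel $T$ of $M\to\Sigma M$ has $\hd_0(T)<\infty$. Since $T=H_0(T)$, its degree is finite. The bound is uniform in $M$, again by taking direct sums.
\end{proof}

\subsection{Homology of Torelli groups}
In the linear case, let $\mathcal I_n$ be the kernel $\mathrm{IA}_n$ of $\Aut(F_n)\to\GL_n(\Z)$. In the symplectic case, let $\mathcal I_n$ be the Torelli group of a surface of genus $n$ with one boundary component. For each $q$, the groups $H_q(\mathcal I_n;\Q)$ form a $\cU$-module $H_q(\mathcal I;\Q)$.

The next statement, known as central stability, was proved in \cite{MPW} for $q\le2$, with integer coefficients. For surfaces, Gaifullin \cite{Gai} has recently obtained much more precise information in all degrees, using the complex of homologous curves. The proof below uses only the standard spectral sequence, so it applies to any family of extensions of the groups $G_n$ which has one.

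\begin{corollary}
For every $q$, the $\cU$-module $H_q(\mathcal I;\Q)$ is presented in finite degree.
\end{corollary}
\begin{proof}
For each $n$ there is a first quadrant homological spectral sequence with
\[ E^2_{p,q}=H_p\bigl(K_\bullet H_q(\mathcal I;\Q)\bigr)(\HH^n), \]
whose limit vanishes in any given total degree once $n$ is large; see \cite{MPW} and \cite{Pa}.

Suppose the corollary holds for all $q'<q$. By Theorem \ref{main} and Lemma \ref{basic}(v), each term $E^2_{p,q'}$ with $q'<q$ vanishes for large $n$. The terms $E^2_{0,q}$ and $E^2_{1,q}$ support no differentials, and they receive differentials from only finitely many of those terms. So they too vanish for large $n$. Apply Lemma \ref{basic}(v).
\end{proof}

\subsection{Other coefficient rings}
The theorem of Church and Ellenberg holds over $\Z$. The uniformity in Lemma \ref{resolutions} allows us to show that Theorem \ref{main} requires every prime to be inverted.

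\begin{theorem} \label{counterexample}
Let $\kk$ be a proper subring of $\Q$. There are a $\VIC(\Z)$-module and an $\SI(\Z)$-module over $\kk$ which are presented in finite degree and have $\hd_2=\infty$.
\end{theorem}
\begin{proof}
For $m\ge1$, consider the truncated exponential
\[ \varepsilon_m:\kk[V]\longrightarrow\bigoplus_{i<m}\Sym^i(V_\Q),\qquad[v]\mapsto\sum_{i<m}\frac{v^i}{i!}. \]
Let $\varepsilon=\bigoplus_m\varepsilon_m$, regarded as a homomorphism of $\cU$-modules over $\kk$. By Lemmas \ref{basic} and \ref{resolutions}, its source and target have $h_p<\infty$ for all $p$. So its cokernel $M$ is presented in finite degree. If $\hd_2(M)$ were finite, the long exact sequences would give $\hd_0(\ker\varepsilon)<\infty$.

Let $I\subset\kk[V]$ be the augmentation ideal. The map $\varepsilon_m$ is a ring homomorphism to the truncated symmetric algebra. For $i<m$, it induces on $I^i/I^{i+1}=\Sym^i(V\otimes\kk)$ the inclusion into $\Sym^i(V_\Q)$. Hence $\ker\varepsilon_m=I^m$.

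Let $l$ be a prime which is not invertible in $\kk$. The $\cU$-module $I^m$ surjects onto the degree $m$ part of
\[ \Sym(V/lV)\big/\bigl(v^l\mid v\in V/lV\bigr). \]
This part is zero at $\HH^n$ exactly when $2n(l-1)<m$. So $\hd_0(I^m)\ge m/(2l-2)$ for every $m$. Therefore $\hd_0(\ker\varepsilon)=\infty$, and $\hd_2(M)=\infty$.
\end{proof}

\end{document}
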